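\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{result}{Result}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{nota}[equation]{Notation}
\newtheorem{notarem}[equation]{Notation and Remarks}
\newtheorem{press}[equation]{Review of pressure}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Rank One Symmetric Spaces in Their Isospectral Sets]{Rank One Locally Symmetric Spaces are Extremal in Their Isospectral Sets}
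\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed negatively curved manifold isospectral to a negatively curved locally symmetric space has at least the entropy of that space, with equality exactly when it is itself locally symmetric. Thus, in negative curvature, the Laplace spectrum and the unmarked length spectrum with multiplicities together detect local symmetry in every dimension. We also prove a finite-radius version that needs no curvature hypothesis: the spectrum and the average volume of the balls of one radius detect constant curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$. Its \emph{spectrum} $\Spec(M,g)$ is the list $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ of eigenvalues of the Laplacian $\Delta\geq 0$ on functions, repeated according to multiplicity. Manifolds with equal spectra are called \emph{isospectral}. The question behind the work of Gordon and Sutton \cite{GS} is whether the spectrum reveals that a metric is symmetric. As they point out, this is difficult even for metrics of constant curvature.

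The positive results in the literature restrict the competing metrics in one of three ways.
\begin{itemize}
\item {\bf Low dimension.} The heat invariants detect constant curvature when $n\leq 5$, and the round sphere when $n\leq 6$ \cite{BGM,Tanno}.
\item {\bf Special structure.} The competitor is assumed to be homogeneous \cite{GS,GSS,LR}, K\"ahler \cite{LX}, or already locally symmetric \cite{PS}.
\item {\bf Proximity.} Round, flat and hyperbolic metrics are spectrally isolated \cite{Tanno2,Ku,Sh}. DeWitt, Durham, Marshall Reber and O'Hare \cite{DDMO} recently showed that the length spectrum determines a negatively curved locally symmetric metric among nearby metrics.
\end{itemize}
The heat invariants cannot suffice in general. For instance, the product of the unit $3$-sphere with a closed hyperbolic $3$-manifold has the heat invariants of a flat torus.

We make none of these three restrictions, and ask instead:
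\begin{enumerate}
\item Is a locally symmetric metric extremal in its isospectral set for some natural geometric quantity?
\item Are the locally symmetric metrics the only extremals?
\end{enumerate}
For spaces of rank one the relevant quantity turns out to be the size of metric balls.

\begin{result}[Theorem~\ref{thm.balls} and Corollary~\ref{cor.cross}]
Let $M$ be isospectral to a closed manifold $N$ of constant curvature, and fix $0<r<\inj(N)$. The average volume of the balls of radius $r$ is at least as large in $M$ as in $N$, with equality if and only if $M$ has constant curvature. Moreover, each compact rank one symmetric space is the unique maximizer of the mean distance in its isospectral set.
\end{result}

Our main result corresponds to $r=\infty$. For a closed manifold $M$ of negative sectional curvature, let $h(M)$ be the exponential growth rate of the volume of balls in the universal cover. This \emph{entropy} equals the topological entropy of the geodesic flow \cite{Manning}, and also the exponential growth rate of the number of closed geodesics.

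\begin{result}[Main Result, Theorem~\ref{thm.main} and Corollary~\ref{cor.length}]
Let $M$ and $N$ be isospectral closed manifolds of negative curvature, with $N$ locally symmetric. Then $h(M)\geq h(N)$, with equality if and only if $M$ is locally symmetric. In particular, if $M$ and $N$ also have the same length spectrum with multiplicities, then they are locally isometric.
\end{result}

Result 2 resembles the minimal entropy theorem of Besson, Courtois and Gallot \cite{BCG}. That theorem requires a map $M\to N$ of non-zero degree, whereas we assume no topological relation between $M$ and $N$ and no marking of the lengths.

These results fall short of showing that the Laplace spectrum \emph{alone} detects local symmetry, because we cannot exclude strict inequality. Each theorem needs one real number in addition to the spectrum. In negative curvature we do show that a counterexample would have exponentially large length multiplicities (Corollary~\ref{cor.length}).

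Several of our ideas come from elsewhere. The inequality in Result 1 is a Riemannian analogue of the spectral excess theorem of Fiol and Garriga \cite{FG} for distance-regular graphs, and its equality case uses Green's method of averaging the Riccati equation \cite{Green}. Result 2 rests on the trace formula of \cite{CdV,DG,Donnelly}. When the entropies agree, the leading term of that formula shows that Liouville measure has maximal entropy. This is the hypothesis of Katok's entropy conjecture \cite{Katok}. We avoid the conjecture by using the second term, whose average over long geodesics is a Rayleigh quotient. This forces the horospheres to have constant mean curvature, and then \cite{FL,BFL,BCG} apply. The closest earlier criterion known to us is Ledrappier's \cite{Led}, which uses the bottom of the spectrum of the universal cover rather than the spectrum of $M$.

The paper is arranged as follows. Section~\ref{sec.balls} proves Result 1. In Section~\ref{sec.neg} we estimate the distance function and the volume density in negative curvature and recall the facts we need from dynamics. Section~\ref{sec.main} proves the main theorem, and Section~\ref{sec.length} applies it to length spectra.

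\section{Balls in isospectral manifolds}\label{sec.balls}

\begin{dfn}
Let $M$ be a closed Riemannian manifold with distance function $d$.
\begin{enumerate}
\item[(i)] The \emph{average ball volume} is $V_M(r)=\vol(M)^{-1}\int_M\vol B(x,r)\,dx$.
\item[(ii)] The \emph{mean distance} is
$$\overline{d}(M)=\frac{1}{\vol(M)^2}\int_{M\times M}d(x,y)\,dx\,dy=\int_0^\infty\Big(1-\frac{V_M(r)}{\vol(M)}\Big)dr.$$
\end{enumerate}
\end{dfn}

\begin{thm}\label{thm.balls}
Let $N$ be a closed manifold that is flat or locally symmetric of rank one, and let $0<r<\inj(N)$. If $M$ is isospectral to $N$, then
$$V_M(r)\geq V_N(r).$$
If $N$ has constant curvature, then equality holds if and only if $M$ has constant curvature.
\end{thm}

\begin{cor}\label{cor.cross}
Let $N$ be a compact rank one symmetric space and let $M$ be isospectral to $N$. Then $\diam(M)\leq\diam(N)$ and $\overline{d}(M)\leq\overline{d}(N)$. The mean distances are equal only if $M$ is isometric to $N$.
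\end{cor}

The following notation is used throughout the paper.

\begin{notarem}\label{nota.basic}\text{}
\begin{enumerate}
\item[(i)] We write $\phi_t$ for the geodesic flow on the unit tangent bundle $\pi:SM\to M$, and $m$ for the Liouville probability measure. For $v\in S_xM$, let $c(v)$ be the distance to the cut point in the direction $v$. In polar coordinates about $x$ the volume element is $J(v,s)\,ds\,dv$. When $y=\exp_x(sv)$ and $s<c(v)$, we also write $J(x,y)$ for $J(v,s)$.

\item[(ii)] The dimension, the volume and the total scalar curvature are spectral invariants \cite{BGM}. Hence so is $\int_{SM}\Ric(v,v)\,dm$.

\item[(iii)] The kernel of $\cos(t\sqrt\Delta)$ is supported in $\{d\leq|t|\}$. Put $\chi_+^a(\sigma)=\sigma_+^a/\Gamma(a+1)$, continued analytically in $a$, so that $(\chi_+^a)'=\chi_+^{a-1}$ and $\chi_+^{-1}=\delta$. Hadamard's parametrix for the kernel is
\begin{equation}\label{eq.had}
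\pi^{\frac{1-n}{2}}|t|\sum_{k=0}^{K}4^{-k}u_k(x,y)\,\chi_+^{k-\frac{n+1}{2}}\big(t^2-d(x,y)^2\big).
\end{equation}
The $u_k$ are smooth off the cut locus. With $d=d(x,y)$ and $y=\exp_x(dv)$,
\begin{equation}\label{eq.u}
u_0=d^{\frac{n-1}{2}}J^{-\frac12},\qquad \frac{u_1}{u_0}(x,y)=-\frac1d\int_0^d\frac{\Delta_yu_0}{u_0}\big(x,\exp_x(sv)\big)\,ds.
\end{equation}
For $|t|$ less than the injectivity radius, the error has any prescribed number of continuous derivatives once $K$ is large. On the universal cover of a closed negatively curved manifold this holds for all $t$. See \cite{Berard}.
\end{enumerate}
\end{notarem}

For the rest of this section $M$ and $N$ are as in Theorem~\ref{thm.balls}. The volume density of $N$ depends only on the radius, and we denote it by $J_0(s)$. Let $\varphi_\lambda$ be the regular solution of
$$\varphi''+\frac{J_0'}{J_0}\varphi'+\lambda\varphi=0,\qquad \varphi(0)=1,$$
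and set
$$F_r(\lambda)=\vol(S^{n-1})\int_0^r\varphi_\lambda(s)J_0(s)\,ds.$$

\begin{lem}\label{lem.defect}
Let $0<r<\inj(N)$. The kernel $K_r$ of the operator $F_r(\Delta)$ on $M$ is square integrable, is supported in $\{d\leq r\}$, and satisfies
\begin{equation}\label{eq.defect}
\int_{\{d\leq r\}}(K_r-1)^2\,dx\,dy=\vol(M)\big(V_M(r)-V_N(r)\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\lambda=z^2$ with $z$ complex, and put $E=|\varphi_\lambda'|^2+|z|^2|\varphi_\lambda|^2$. Since $J_0'/J_0$ is bounded below on $(0,r]$, the differential equation gives $E'\leq(C+2|\operatorname{Im}z|)E$. Hence $F_r(z^2)$ is an even entire function bounded by a multiple of $e^{r|\operatorname{Im}z|}$. By the Paley--Wiener--Schwartz theorem, $F_r(z^2)=\langle\Psi,\cos(tz)\rangle$ for an even distribution $\Psi$ supported in $[-r,r]$. Finite propagation speed now gives the statement about the support, as in \cite{CGT}.

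On $N$, the mean of a $\lambda$-eigenfunction $u$ over the sphere of radius $s$ about $x$ is $\varphi_\lambda(s)u(x)$ \cite[Chapter 6]{Besse}. So the kernel of $F_r(\Delta)$ on $N$ is $\one_{\{d\leq r\}}$. The Hilbert--Schmidt norm of $F_r(\Delta)$ depends only on the spectrum, and therefore on $M$ we have
$$\int K_r^2=\sum_jF_r(\lambda_j)^2=\vol(M)V_N(r).$$
Constants are eigenfunctions with eigenvalue zero, so also
$$\int K_r=\vol(M)F_r(0)=\vol(M)V_N(r).$$
Expanding the square gives Equation~\ref{eq.defect}.
\end{proof}

\begin{lem}\label{lem.front}
Suppose that $V_M(r)=V_N(r)$ for some $0<r<\inj(N)$. Then $c(v)\geq r$ and $J(v,r)=J_0(r)$ for every $v\in SM$.
\end{lem}

\begin{proof}
First take $v\in S_{x_0}M$ with $c(v)>r$, and let $y_0=\exp_{x_0}(rv)$. We claim that, for some $\epsilon>0$, the parametrix \eqref{eq.had} is valid for $(x,y)$ near $(x_0,y_0)$ and $|t|<r+\epsilon$. Multiply it by a function of $y$ that is supported off the cut locus of $x_0$ and equals $1$ near the segment from $x_0$ to $y_0$. The new error in the wave equation is supported at points $z$ away from the segment and at times $|t|\geq d(x,z)$. The segment is the only minimizing path, so $d(x,z)+d(z,y)>r+\epsilon$ at these points. The claim follows from finite propagation speed.

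Pair \eqref{eq.had} with $\Psi$. For $K$ large we find that, near $(x_0,y_0)$,
$$K_r=\sum_{k=0}^Ku_k\,G_k(d^2)+\text{(a continuous function)}.$$
Here the $G_k(\sigma)$ are distributions near $\sigma=r^2$ that depend only on $\Psi$ and $n$, and they satisfy $G_{k-1}=-4G_k'$. The same formula holds on $N$, where the coefficients are functions $u_k^N(\sigma)$ and the left side is $\one_{\{\sigma\leq r^2\}}$. There it is a linear ordinary differential equation of order $K$ for $G_K$, with smooth coefficients, non-vanishing leading coefficient and bounded right side. Consequently $G_1,\dots,G_K$ are continuous, and so is $u_0^NG_0-\one_{\{\sigma\leq r^2\}}$. Returning to $M$, we conclude that
$$K_r-(J_0/J)^{1/2}\,\one_{\{d\leq r\}}$$
is continuous near $(x_0,y_0)$. But $K_r=\one_{\{d\leq r\}}$ by Equation~\ref{eq.defect}. Hence $J(v,r)=J_0(r)$ whenever $c(v)>r$.

By Lemma~\ref{lem.defect} the function $V_M-V_N$ has a local minimum at $r$. Comparing right derivatives gives
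$$J_0(r)\leq\int_{\{c>r\}}J(v,r)\,dm=J_0(r)\,m\{c>r\}.$$
Thus $\{c>r\}$ has full measure and is dense. The lemma follows from the continuity of $c$ and $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.balls}]
The inequality is contained in Lemma~\ref{lem.defect}. Let $N$ have constant curvature $\kappa$. If $M$ has constant curvature, then that curvature is $\kappa$ by \ref{nota.basic}(ii). Balls in $M$ are images of balls in the universal cover, so $V_M(r)\leq V_N(r)$ and equality holds.

Conversely, assume equality. By Lemma~\ref{lem.front}, no geodesic of $M$ has a conjugate point in $(0,r]$. Let $A(v,s)$ be the shape operator at $\exp(sv)$ of the geodesic sphere of radius $s$. Let $S$ solve $S''+\kappa S=0$ with $S(0)=0$ and $S'(0)=1$, and put $B=A-(S'/S)I$. Then $\tr B=\partial_s\log(J/J_0)$, and the Riccati equation $A'+A^2+R=0$ gives
$$(S^2\tr B)'=-S^2\big(|B|^2+\Ric(\phi_sv,\phi_sv)-(n-1)\kappa\big).$$
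Integrate over $SM$. The last two terms cancel, by \ref{nota.basic}(ii) and the invariance of $m$. Two integrations in the radial variable now yield
$$\int_{SM}\log\frac{J(v,r)}{J_0(r)}\,dm=-\int_0^r\frac{1}{S(s)^2}\int_0^sS(t)^2\int_{SM}|B(v,t)|^2\,dm\,dt\,ds.$$
The left side vanishes by Lemma~\ref{lem.front}. So $B=0$, and the Riccati equation shows that every sectional curvature equals $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.cross}]
Let $D=\diam(N)=\inj(N)$. Letting $r\to D$ in Theorem~\ref{thm.balls} gives $V_M(D)=\vol(M)$, so $\diam(M)\leq D$. Integrating the inequality in $r$ gives $\overline{d}(M)\leq\overline{d}(N)$.

If the mean distances agree, then $V_M=V_N$ on $(0,D)$. By Lemma~\ref{lem.front}, $M$ is a harmonic manifold with the same volume density as $N$. In particular it is Einstein with positive Einstein constant, so its universal cover is compact. By Szab\'o's theorem \cite{Szabo}, a compact simply connected harmonic manifold is a rank one symmetric space. These spaces are distinguished by their volume densities, so $M$ and $N$ have isometric universal covers. Their volumes are equal. Hence either both are simply connected, or both are quotients of the same round sphere by a free involution, which must be the antipodal map.
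\end{proof}

\section{Negatively curved metrics}\label{sec.neg}

In this section $M$ is closed with sectional curvature at most $-a^2$, where $a>0$. The functions $d$ and $J$ are taken on the universal cover $\tM$, where they are smooth off the diagonal. We write $f=\log J$.

\begin{lem}\label{lem.der}
Fix $\delta>0$. On $\{d\geq\delta\}\subset\tM\times\tM$, every covariant derivative of positive order of $d$ and of $f$ is bounded. Those derivatives that involve both variables are $O(e^{-ad/2})$.
\end{lem}

\begin{proof}
All derivatives are bounded on $\{d=\delta\}$ by cocompactness. Let $\nabla$ and $\Delta$ act in the second variable $y$. Put $X=\nabla d$ and $A=\nabla^2d$. By Hessian comparison, $A$ is bounded and $A\geq a$ on $X^\perp$. For a covariant $k$-tensor $T$, let $A\cdot T$ be the sum of the $k$ tensors obtained by applying $A$ in one slot. Let $T^\perp$ be the restriction of $T$ to $X^\perp$. Since $\nabla_XX=0$, an equation $\nabla_XT+A\cdot T=Z$ implies
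\begin{equation}\label{eq.damp}
X|T^\perp|\leq-a|T^\perp|+|Z|.
\end{equation}

Differentiate $|\nabla d|^2=1$ a total of $k\geq3$ times and commute derivatives. This gives such an equation for $T=\nabla^kd$. The term $Z$ is a polynomial in $\nabla d,\dots,\nabla^{k-1}d$, the curvature, and derivatives of the curvature. Differentiating only $k-1$ times expresses every component of $T$ having $X$ in some slot as a polynomial of the same kind. By Equation~\ref{eq.damp} and induction, every $\nabla^kd$ with $k\geq1$ is bounded.

Next let $c\in\{0,a/2\}$. Let $p$ be a function whose derivatives of all orders $\geq 0$ are bounded on $\{d=\delta\}$. We claim:
\begin{quote}
$(*)$ If $\nabla^k(Xp)=O(e^{-cd})$ for all $k\geq0$, then $\nabla^kp=O(e^{-cd})$ for all $k\geq1$. If $c>0$, then $p$ is also bounded.
\end{quote}
Indeed, $\nabla_X\nabla^kp+A\cdot\nabla^kp$ equals $\nabla^k(Xp)$ plus a combination of $\nabla p,\dots,\nabla^{k-1}p$ with bounded coefficients. Each component of $\nabla^kp$ having $X$ in some slot equals a component of $\nabla^{k-1}(Xp)$ plus such a combination. So the first assertion follows from Equation~\ref{eq.damp} by induction. The second follows by integrating $Xp$ along geodesics.

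Since $Xf=\tr A=-\Delta d$, the case $c=0$ of $(*)$ bounds the $y$-derivatives of $f$. Finally, let $\partial^\alpha$ be a derivative of positive order in the first variable, in normal coordinates. Then
\begin{align*}
X\partial^\alpha d&=-\frac12\sum_{0<\beta<\alpha}\binom{\alpha}{\beta}\langle\nabla\partial^\beta d,\nabla\partial^{\alpha-\beta}d\rangle,\\
X\partial^\alpha f&=-\Delta\partial^\alpha d-\sum_{0<\beta\leq\alpha}\binom{\alpha}{\beta}\langle\nabla\partial^\beta d,\nabla\partial^{\alpha-\beta}f\rangle.
\end{align*}
Apply $(*)$ with $c=a/2$ and induct on $|\alpha|$, first for $d$ and then for $f$.
\end{proof}

\begin{nota}\label{nota.HQ}
For $v\in S\tM$ and $s>0$, put $y=\pi v$ and $x=\pi\phi_{-s}v$, and define
$$H_s(v)=-\Delta_yd(x,y),\qquad Q_s(v)=\frac{\Delta_yJ^{-1/2}}{J^{-1/2}}(x,y)=-\frac14|\nabla f|^2-\frac12\Delta f.$$
Both functions descend to $SM$. Changing $s$ moves only $x$, so by Lemma~\ref{lem.der} their $s$-derivatives are $O(e^{-as/2})$. Hence they converge uniformly and exponentially fast to continuous functions
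$$H=\lim_{s\to\infty}H_s,\qquad Q=\lim_{s\to\infty}Q_s.$$
The function $H$ is the mean curvature of the unstable horospheres. If $M$ is locally symmetric, then $f$ is a function of $d$ with $f'\to h(M)$ and $f''\to0$. In that case
\begin{equation}\label{eq.sym}
H\equiv h(M),\qquad Q\equiv\tfrac14h(M)^2.
\end{equation}
\end{nota}

\begin{prop}\label{prop.ray}
Every closed negatively curved manifold satisfies
$$\int_{SM}Q\,dm\geq\frac14\int_{SM}H^2\,dm.$$
\end{prop}

\begin{proof}
Fix $x$ and let $\psi=J(x,\cdot)^{-1/2}$. Then $\psi^2\,dy=ds\,dv$ in polar coordinates about $x$, and
$$\Div(\psi\nabla\psi)=\Big(\frac14|\nabla f|^2-\frac{\Delta\psi}{\psi}\Big)\psi^2.$$
At $\exp_x(sv)$ the radial derivative of $f$ is $H_s(\phi_sv)$, so $|\nabla f|^2\geq H_s(\phi_sv)^2$. Apply the divergence theorem on $\{1\leq d(x,\cdot)\leq R\}$, average over $x$ in a fundamental domain, and use the invariance of $m$. This gives
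$$\int_1^R\int_{SM}\Big(Q_s-\frac14H_s^2\Big)dm\,ds\geq\frac12\int_{SM}(H_R-H_1)\,dm.$$
The right side is bounded. Divide by $R$ and let $R\to\infty$.
\end{proof}

\begin{press}\label{rev.press}
Let $\mathcal C$ be the set of oriented closed geodesics of $M$, iterates included. Write $\ell_\gamma$ for the length of $\gamma$, and let $\mathcal C_T=\{\gamma\in\mathcal C:T<\ell_\gamma\leq T+1\}$. The \emph{pressure} of a continuous function $F$ on $SM$ is
$$P(F)=\sup_\mu\Big(h_\mu+\int F\,d\mu\Big),$$
where $\mu$ ranges over the invariant probability measures of the geodesic flow and $h_\mu$ is the entropy of $\mu$. A maximizing measure is an \emph{equilibrium state}. We use the following standard facts \cite{BR,Franco,PPS}.
\begin{enumerate}
\item[(i)] We have $P(0)=h(M)$ and
$$P(F)=\lim_{T\to\infty}\frac1T\log\sum_{\gamma\in\mathcal C_T}e^{\int_\gamma F}.$$
This is usually stated for H\"older $F$, and it extends to continuous $F$ by uniform approximation.
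\item[(ii)] We have $P(-H)=0$, and $m$ is the only equilibrium state of $-H$.
\item[(iii)] The map $\mu\mapsto h_\mu$ is upper semicontinuous. Hence equilibrium states exist. Moreover, if $F$ has a unique equilibrium state $\mu$, then for every continuous $G$ we have $P(F+\epsilon G)=P(F)+\epsilon\int G\,d\mu+o(\epsilon)$.
\end{enumerate}
\end{press}

We will recognize locally symmetric metrics by the following theorem. It combines work of Foulon and Labourie, of Benoist, Foulon and Labourie, and of Besson, Courtois and Gallot.

\begin{thm}[\cite{FL,BFL}, {\cite[Section 9.C]{BCG}}]\label{thm.ah}
If the horospheres of a closed negatively curved manifold all have the same constant mean curvature, then the manifold is locally symmetric.
\end{thm}

\section{Proof of the Main Theorem}\label{sec.main}

\begin{thm}\label{thm.main}
Let $M$ and $N$ be isospectral closed manifolds of negative sectional curvature, and suppose that $N$ is locally symmetric. Then $h(M)\geq h(N)$. Equality holds if and only if $M$ is locally symmetric.
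\end{thm}

We first describe two terms of the trace formula. The existence of such an expansion is classical \cite{CdV,DG,Donnelly}. What we need is the behavior of its coefficients on long geodesics.

\begin{prop}\label{prop.trace}
Let $M$ be closed and negatively curved. There are numbers $w_\gamma>0$ and $b_\gamma$, for $\gamma\in\mathcal C$, with the following properties.
\begin{enumerate}
\item For each $L>0$, the sums
$$W(L)=\sum_{\ell_\gamma=L}w_\gamma\qquad\text{and}\qquad B(L)=\sum_{\ell_\gamma=L}w_\gamma b_\gamma$$
are determined by the spectrum of $M$.
\item As $\ell_\gamma\to\infty$, we have $\log w_\gamma=-\frac12\int_\gamma H+O(\log\ell_\gamma)$.
\item As $\ell_\gamma\to\infty$, we have $b_\gamma=\frac1{\ell_\gamma}\int_\gamma Q+o(1)$.
\end{enumerate}
The error terms are uniform in $\gamma$.
\end{prop}

\begin{proof}
The elements of $\mathcal C$ correspond to the non-trivial conjugacy classes of $\pi_1(M)$. We use $\gamma$ also for a deck transformation in the class. Let $M_\gamma$ be the quotient of $\tM$ by its centralizer, and put $L=\ell_\gamma$.

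The function $d_\gamma(x)=d(x,\gamma x)$ is smooth, proper and convex on $M_\gamma$. Its critical set is the unique closed geodesic $Z\subset M_\gamma$, on which $d_\gamma=L$. The length of $Z$ is the primitive length $\ell^\sharp_\gamma$. The Hessian of $d_\gamma$ in a direction normal to $Z$ is the index form of a Jacobi field $Y$ having that initial value. It is therefore at least
\begin{equation}\label{eq.hess}
\int_0^L\big(|Y'|^2+a^2|Y|^2\big)\,ds\geq a\tanh(aL)\,|Y(0)|^2.
\end{equation}
So Laplace's method applies, and we define $w_\gamma$ and $b_\gamma$ by the following expansion as $\tau\to0$:
\begin{multline}\label{eq.lap}
(4\pi\tau)^{-\frac n2}\int_{M_\gamma}e^{-d_\gamma(x)^2/4\tau}\,(u_0+\tau u_1)(x,\gamma x)\,dx\\
=(4\pi\tau)^{-\frac12}e^{-L^2/4\tau}\,w_\gamma\big(1-b_\gamma\tau+O(\tau^2)\big).
\end{multline}

(1) The distribution $\sum_j\cos(t\sqrt{\lambda_j})$ is a locally finite sum over conjugacy classes. The term for $\gamma$ is the integral over $M_\gamma$ of the wave kernel of $\tM$ at $(x,\gamma x)$. The term for the identity is smooth for $t>0$, by \eqref{eq.had}.

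For $\gamma\in\mathcal C$, push the measure $u_k(x,\gamma x)\,dx$ forward by $\sigma=d_\gamma^2$. By the Morse--Bott lemma, the resulting density is $(\sigma-L^2)_+^{(n-3)/2}$ times a smooth function. According to \eqref{eq.had} it is to be convolved with $\chi_+^{k-(n+1)/2}$. Since $\chi_+^p*\chi_+^q=\chi_+^{p+q+1}$, the term for $\gamma$ is smooth for $t>0$ except at $t=L$. There it has an expansion in the distributions $t\chi_+^{j-1}(t^2-L^2)$ with $j\geq0$.

To identify the coefficients, integrate against $(\pi\tau)^{-1/2}e^{-t^2/4\tau}$ over $t>0$. This takes the $k$th term of \eqref{eq.had} to $(4\pi\tau)^{-n/2}e^{-d^2/4\tau}\tau^ku_k$. It takes $t\chi_+^{j-1}(t^2-L^2)$ to $(4\pi\tau)^{-1/2}(4\tau)^je^{-L^2/4\tau}$. Comparing with Equation~\ref{eq.lap}, we find that near $t=L$
$$\sum_j\cos(t\sqrt{\lambda_j})=\tfrac12W(L)\,\delta(t-L)-\tfrac14LB(L)\,\one_{\{t>L\}}+\text{(a continuous function)}.$$
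This proves (1).

(2) Write $d_\gamma^2=L^2+2L\Phi$, so that $\Phi=(d_\gamma-L)+(d_\gamma-L)^2/2L$. Use Fermi coordinates along $Z$, with volume density $\rho$. After removing the factor $e^{-L^2/4\tau}$, the integral in Equation~\ref{eq.lap} over each normal slice has phase $\Phi$, small parameter $2\tau/L$, and leading amplitude $\rho\,u_0(x,\gamma x)$.

By Lemma~\ref{lem.der}, each derivative of positive order of $\Phi$ and of $\log(\rho u_0)$ is bounded along $Z$, independently of $\gamma$. By Equation~\ref{eq.hess}, the inverse of the normal Hessian $\Phi''$ is also bounded independently of $\gamma$. Hence the first correction in Laplace's method is $O(\tau/L)$ relative to the leading term, uniformly in $\gamma$. Using Equation~\ref{eq.u}, we obtain
\begin{equation}\label{eq.wb}
w_\gamma=\int_Z\omega,\qquad b_\gamma=-\frac1{w_\gamma}\int_Z\frac{u_1}{u_0}(x,\gamma x)\,\omega+O(1/L),
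\end{equation}
where $\omega=J(x,\gamma x)^{-1/2}(\det\Phi'')^{-1/2}\,ds$.

Let $x\in Z$ and let $v$ be the tangent vector to $\gamma$ at $x$. Since $H_s\to H$ exponentially fast,
$$\log J(x,\gamma x)=\int_1^LH_s(\phi_sv)\,ds+O(1)=\int_\gamma H+O(1).$$
The determinant of $\Phi''$ is bounded above and below, and $\ell_\gamma^\sharp$ lies between a positive constant and $L$. This proves (2).

(3) Lemma~\ref{lem.der} and the first formula in Equation~\ref{eq.u} give
$$\frac{\Delta_yu_0}{u_0}\big(x,\exp_x(sv)\big)=Q_s(\phi_sv)+O(1/s)\qquad(s\geq1).$$
The left side is bounded for $s\leq1$. The second formula in Equation~\ref{eq.u} now shows that
$$-\frac{u_1}{u_0}(x,\gamma x)=\frac1L\int_\gamma Q+O\Big(\frac{\log L}{L}\Big)$$
for all $x\in Z$. Substituting in Equation~\ref{eq.wb} proves (3).
\end{proof}

\begin{cor}\label{cor.inv}
Within the class of closed negatively curved manifolds, the spectrum determines:
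\begin{enumerate}
\item the set of lengths of closed geodesics;
\item the pressure $P(-H/2)$;
\item for all large $T$, the average $\beta_T=\sum_{\mathcal C_T}w_\gamma b_\gamma\big/\sum_{\mathcal C_T}w_\gamma$.
\end{enumerate}
\end{cor}

\begin{proof}
The lengths are the numbers $L$ with $W(L)>0$. By Proposition~\ref{prop.trace}(2) and \ref{rev.press}(i), the pressure $P(-H/2)$ is the exponential growth rate of $\sum_{T<L\leq T+1}W(L)$. Finally, $\beta_T$ is the quotient of $\sum_{T<L\leq T+1}B(L)$ by this sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Put $h=h(N)$. On $N$, Equation~\ref{eq.sym} and Proposition~\ref{prop.trace}(3) give $P(-H/2)=h/2$ and $\beta_T\to h^2/4$. By Corollary~\ref{cor.inv} the same is true on $M$:
\begin{equation}\label{eq.two}
P(-H/2)=\frac h2,\qquad\lim_{T\to\infty}\beta_T=\frac{h^2}4.
\end{equation}
From now on $H$, $Q$, $P$ and $m$ refer to $M$.

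Let $\mu$ be any equilibrium state of $-H/2$. Then
$$h=h_\mu+\Big(h_\mu-\int H\,d\mu\Big)\leq P(0)+P(-H)=h(M),$$
which is the required inequality. If $M$ is locally symmetric, then $P(-H/2)=h(M)/2$ by Equation~\ref{eq.sym}, and equality holds.

Conversely, suppose that $h(M)=h$. Then $h_\mu=h$ and $h_\mu-\int H\,d\mu=0$, so $\mu=m$ by \ref{rev.press}(ii). Thus $m$ is the unique equilibrium state of $-H/2$, and
\begin{equation}\label{eq.mean}
\int_{SM}H\,dm=h.
\end{equation}

Let $\epsilon>0$. By Jensen's inequality,
$$-\epsilon\,\frac{\sum_{\mathcal C_T}w_\gamma\int_\gamma Q}{\sum_{\mathcal C_T}w_\gamma}\leq\log\frac{\sum_{\mathcal C_T}w_\gamma e^{-\epsilon\int_\gamma Q}}{\sum_{\mathcal C_T}w_\gamma}.$$
Divide by $T$ and let $T\to\infty$. The left side tends to $-\epsilon h^2/4$, by Proposition~\ref{prop.trace}(3) and Equation~\ref{eq.two}. By Proposition~\ref{prop.trace}(2) and \ref{rev.press}(i), the right side tends to $P(-H/2-\epsilon Q)-P(-H/2)$. By \ref{rev.press}(iii), this difference equals $-\epsilon\int Q\,dm+o(\epsilon)$. Letting $\epsilon\to0$, we obtain $\int Q\,dm\leq h^2/4$.

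Proposition~\ref{prop.ray} and Equation~\ref{eq.mean} now give
$$\int_{SM}(H-h)^2\,dm=\int_{SM}H^2\,dm-h^2\leq4\int_{SM}Q\,dm-h^2\leq0.$$
Hence $H$ is constant, and $M$ is locally symmetric by Theorem~\ref{thm.ah}.
\end{proof}

\section{Length spectra and multiplicities}\label{sec.length}

\begin{dfn}
Let $M$ be closed and negatively curved. The \emph{multiplicity} $\nu_M(L)$ is the number of $\gamma\in\mathcal C$ with $\ell_\gamma=L$. The function $\nu_M$ is the \emph{length spectrum with multiplicities}.
\end{dfn}

\begin{cor}\label{cor.length}
Let $M$ and $N$ be as in Theorem~\ref{thm.main}. Then $M$ is locally isometric to $N$ under any one of the following conditions:
\begin{enumerate}
\item $h(M)\leq h(N)$;
\item $M$ and $N$ have the same length spectrum with multiplicities;
\item for every $\epsilon>0$, we have $\nu_M(L)\leq e^{\epsilon L}\nu_N(L)$ for all large $L$.
\end{enumerate}
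Condition (3) holds, in particular, whenever $\nu_M$ grows subexponentially.
\end{cor}

\begin{proof}
Clearly (2) implies (3), and (3) implies (1) by \ref{rev.press}(i). The last sentence follows from Corollary~\ref{cor.inv}(1), which shows that $\nu_N(L)\geq1$ whenever $\nu_M(L)\geq1$.

Assume (1). By Theorem~\ref{thm.main}, $M$ is locally symmetric and $h(M)=h(N)$. It remains to compare the universal covers. Consider the hyperbolic space of real dimension $n\geq2e$ over the division algebra of dimension $e\in\{1,2,4,8\}$, where $n=16$ if $e=8$. Up to scaling, its Jacobi operator has eigenvalues $-1$ and $-4$, with multiplicities $n-e$ and $e-1$. So its entropy is $n+e-2$ and its Einstein constant is $-(n+3e-4)$. The ratio of the squared entropy to the absolute value of the Einstein constant is scale invariant. For $e=1,2,4,8$ it takes the values
$$n-1,\qquad\frac{n^2}{n+2},\qquad\frac{(n+2)^2}{n+8},\qquad\frac{121}{9}.$$
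The values that occur in any given dimension are distinct. By \ref{nota.basic}(ii), $M$ and $N$ have the same dimension and the same Einstein constant. Their universal covers are therefore isometric.
\end{proof}

\begin{rem}
The trace formula gives the total weight $W(L)$ of the closed geodesics of length $L$, but not their number $\nu_M(L)$. This is the only reason that Theorem~\ref{thm.main} involves the entropy. We do not know whether the Laplace spectrum of a negatively curved manifold determines its entropy. If it does, then by Theorem~\ref{thm.main} the Laplace spectrum alone detects local symmetry in negative curvature.
\end{rem}

\begin{thebibliography}{DDMO}

\bibitem[BFL]{BFL} Y. Benoist, P. Foulon and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. {\bf 5} (1992), 33--74.

\bibitem[B\'e]{Berard} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. {\bf 155} (1977), 249--276.

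\bibitem[BGM]{BGM} M. Berger, P. Gauduchon and E. Mazet, \emph{Le spectre d'une vari\'et\'e riemannienne}, Lecture Notes in Math. 194, Springer, 1971.

\bibitem[Bes]{Besse} A. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. {\bf 5} (1995), 731--799.

\bibitem[BR]{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. {\bf 29} (1975), 181--202.

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. {\bf 17} (1982), 15--53.

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{Spectre du laplacien et longueurs des g\'eod\'esiques p\'eriodiques II}, Compositio Math. {\bf 27} (1973), 159--184.

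\bibitem[DDMO]{DDMO} J. DeWitt, S. Durham, J. Marshall Reber and T. A. O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

\bibitem[Do]{Donnelly} H. Donnelly, \emph{On the wave equation asymptotics of a compact negatively curved manifold}, Invent. Math. {\bf 45} (1978), 115--137.

\bibitem[DG]{DG} J. J. Duistermaat and V. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. {\bf 29} (1975), 39--79.

\bibitem[FG]{FG} M. A. Fiol and E. Garriga, \emph{From local adjacency polynomials to locally pseudo-distance-regular graphs}, J. Combin. Theory Ser. B {\bf 71} (1997), 162--183.

\bibitem[FL]{FL} P. Foulon and F. Labourie, \emph{Sur les vari\'et\'es compactes asymptotiquement harmoniques}, Invent. Math. {\bf 109} (1992), 97--111.

\bibitem[Fr]{Franco} E. Franco, \emph{Flows with unique equilibrium states}, Amer. J. Math. {\bf 99} (1977), 486--514.

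\bibitem[GSS]{GSS} C. S. Gordon, D. Schueth and C. J. Sutton, \emph{Spectral isolation of bi-invariant metrics on compact Lie groups}, arXiv:0710.2911.

\bibitem[GS]{GS} C. S. Gordon and C. J. Sutton, \emph{Spectral isolation of naturally reductive metrics on simple Lie groups}, arXiv:0707.0853.

\bibitem[Gr]{Green} L. W. Green, \emph{A theorem of E. Hopf}, Michigan Math. J. {\bf 5} (1958), 31--34.

\bibitem[Ka]{Katok} A. Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems {\bf 2} (1982), 339--365.

\bibitem[Ku]{Ku} R. Kuwabara, \emph{On the characterization of flat metrics by the spectrum}, Comment. Math. Helv. {\bf 55} (1980), 427--444.

\bibitem[LR]{LR} E. A. Lauret and J. S. Rodr\'iguez, \emph{Spectrally distinguishing symmetric spaces I}, arXiv:2311.09719.

\bibitem[Le]{Led} F. Ledrappier, \emph{Harmonic measures and Bowen--Margulis measures}, Israel J. Math. {\bf 71} (1990), 275--287.

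\bibitem[LX]{LX} K. Liu and H. Xu, \emph{A proof of the spectral rigidity for complex projective space}, arXiv:2611.03536.

\bibitem[Ma]{Manning} A. Manning, \emph{Topological entropy for geodesic flows}, Ann. of Math. {\bf 110} (1979), 567--573.

\bibitem[PPS]{PPS} F. Paulin, M. Pollicott and B. Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque {\bf 373} (2015).

\bibitem[PS]{PS} S. Pujahari and P. P. Satpathy, \emph{Near isospectrality and spectral rigidity for compact locally symmetric manifolds}, arXiv:2606.09320.

\bibitem[Sh]{Sh} V. A. Sharafutdinov, \emph{Local audibility of a hyperbolic metric}, Siberian Math. J. {\bf 50} (2009), 929--944.

\bibitem[Sz]{Szabo} Z. I. Szab\'o, \emph{The Lichnerowicz conjecture on harmonic manifolds}, J. Differential Geom. {\bf 31} (1990), 1--28.

\bibitem[T1]{Tanno} S. Tanno, \emph{Eigenvalues of the Laplacian of Riemannian manifolds}, T\^ohoku Math. J. {\bf 25} (1973), 391--403.

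\bibitem[T2]{Tanno2} S. Tanno, \emph{A characterization of the canonical spheres by the spectrum}, Math. Z. {\bf 175} (1980), 267--274.

\end{thebibliography}

\end{document}
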